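\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}

\title{\bf\Large On the density of periodic orbits for almost every real-analytic potential or metric on a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Poincar\'e's conjecture on the density of periodic orbits for Newton's equation and for the geodesic flow on a closed surface. We prove that periodic orbits are dense in phase space for almost every potential, and for almost every metric in a given conformal class. The probability measure may be carried by real-analytic functions. The same conclusions hold on a residual subset of the usual spaces of analytic functions, which gives a real-analytic closing lemma for geodesic flows. Differentiating spectral invariants along lines, we find a limit of periodic measures whose projection to the surface is uniform. Outside the support of this measure, its fibrewise Hilbert transform is a smooth first integral, and this produces the remaining periodic orbits.
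\end{abstract}

\section{Introduction and main results}

Poincar\'e \cite[\S36]{Poi92} suggested that every solution of the equations of dynamics can be approximated by periodic solutions. This is now understood as a conjecture about typical systems, and its content depends on which perturbations are allowed. His own systems, including the geodesic flows of convex surfaces \cite{Poi05}, are real-analytic and are specified by data on the configuration space. A perturbation within such a class can be localized neither in position nor in velocity.

For general Hamiltonians in the $C^2$ topology, the conjecture was proved by Pugh and Robinson \cite{PuR83}. Rifford \cite{Rif12} closed geodesics by $C^1$-small changes of the metric. Irie \cite{Iri15} proved the $C^\infty$ closing lemma for Reeb flows in dimension three, using the Weyl law of Cristofaro-Gardiner, Hutchings and Ramos \cite{CHR15}. He also showed that the closed geodesics of a $C^\infty$-generic surface are dense in the surface itself. Following the work of Marques, Neves and Song \cite{MNS19} on minimal hypersurfaces, these results were strengthened to equidistribution in \cite{Iri21, LiS23}. Very recently, the $C^\infty$ closing lemma for geodesic flows on surfaces was obtained in \cite{Clo26} and by Li and Li \cite{LiL26}. The latter prove that closed geodesics equidistribute in the unit tangent bundle for a dense $G_\delta$ set of smooth metrics in each conformal class.

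These theorems on smooth systems concern Baire category in $C^\infty$, and two questions remain. The first is whether the conclusion holds for typical \emph{analytic} data. A ball in a Banach space of analytic functions is relatively compact, hence nowhere dense, in $C^\infty$, so a residual subset of $C^\infty$ may miss it entirely. The second is whether the conclusion holds \emph{almost surely}, since a residual set may have probability zero. We answer both questions affirmatively.

Let $(M,g_0)$ be a closed connected smooth Riemannian surface, orientable or not, with area measure $dA$. To $u\in C^\infty(M)$ we associate the Hamiltonian and the metric
\begin{equation}
H_u(x,p)=\tfrac12|p|^2+u(x),\quad (x,p)\in T^*M,\qquad g_u=e^{2u}g_0.
\end{equation}
We consider a random field
\begin{equation}\label{field}
u=u_0+\sum_{j\geq1}\xi_jh_j,\qquad u_0,h_1,h_2,\ldots\in C^\infty(M),
\end{equation}
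under the following hypothesis.
\begin{itemize}
\item[(H)] The functions $u_0$ and $h_j$ are deterministic, and the $h_j$ span a dense subspace of $C^1(M)$. The real random variables $\xi_j$ are independent, and each has a density. The series converges a.s.\ in $C^\infty(M)$.
\end{itemize}
For example, let $(\kappa_j,\varphi_j)$ be the eigenvalues and normalized eigenfunctions of $-\Delta$, let $h_j=e^{-\kappa_j}\varphi_j$, and let the $\xi_j$ be standard Gaussian. If $g_0$ and $u_0$ are analytic, then so is $u$, a.s.

\begin{theorem}\label{thm:as}
Assume {\rm (H)}.
\begin{itemize}
\item[(a)] With probability one, the periodic points of the flow of $H_u$ are dense in $T^*M$. Moreover, for each $E\in\R$, with probability one, if $E$ is a regular value of $u$, then periodic points are dense in $\{H_u=E\}$.
\item[(b)] With probability one, the vectors tangent to closed geodesics are dense in the unit tangent bundle of $g_u$.
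\end{itemize}
\end{theorem}

Call a separable Fr\'echet space $\mathscr X$ of functions on $M$ \emph{admissible} if it is continuously included in $C^\infty(M)$ and dense in $C^1(M)$. If $M$ is an analytic submanifold of $\R^m$, the restrictions of real entire functions form an admissible space. So do the real functions that extend holomorphically to a fixed tubular neighbourhood in a complexification of $M$. A Borel subset of $\mathscr X$ is \emph{prevalent} \cite{HSY92} if some compactly supported probability measure gives full mass to all of its translates.

\begin{theorem}\label{thm:gen}
Every admissible space contains a dense and prevalent $G_\delta$ set of functions $u$ for which the periodic points of $H_u$ are dense in $T^*M$ and the closed geodesics of $g_u$ are dense in the unit tangent bundle.
\end{theorem}

As a consequence, we obtain the closing lemma in the analytic category.

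\begin{cor}\label{cor}
Let $(M,g_0)$ be real-analytic and let $v$ be a nonzero tangent vector. There are real-analytic metrics $g^{(n)}$, converging to $g_0$ uniformly on a fixed complex neighbourhood of $M$, such that $v$ is tangent to a closed geodesic of each $g^{(n)}$.
\end{cor}

\noindent These three statements are proved in Section \ref{sec:density}. In Section \ref{sec:equi}, we describe how the closed geodesics are distributed.

\begin{theorem}\label{thm:equi}
Assume {\rm (H)}. With probability one, if $g_u$ has conjugate points, then its Liouville probability measure is a weak limit of convex combinations of the invariant probability measures on closed geodesics. If $\chi(M)\geq0$, then $g_u$ has conjugate points a.s.
\end{theorem}

The proof of Theorem \ref{thm:as} has two steps. First, we differentiate the spectral invariants of an energy level along a line of potentials and compare the result with the derivative of the volume. This comparison comes from \cite{MNS19, Iri21}; see also Hassell \cite{Has10} for an almost-everywhere argument with Laplace eigenvalues. We need it on \emph{every} line, without perturbing that line (Proposition \ref{prop:line}). It shows that, almost surely, some limit $\mu$ of convex combinations of periodic measures projects to the normalized area of the accessible region.

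The second step is deterministic: for any such $\mu$ that is invariant under time reversal, periodic points are dense in the complement of $\supp\mu$ (Proposition \ref{prop:support}). Here we use the Fourier decomposition of Guillemin and Kazhdan \cite{GuK80} and a special case of the commutator identity of Pestov and Uhlmann \cite{PeU05}. Wave front sets of fibrewise holomorphic invariant distributions were studied by Bohr, Lefeuvre and Paternain \cite{BLP24}.

We use no result of \cite{Clo26, LiL26}, and we claim no novelty for the consequences concerning $C^\infty$-generic metrics. The distinction between metrics with and without conjugate points also appears in \cite{LiL26}.

\section{Elements of contact geometry and microlocal analysis}

We begin with the spectral invariants of embedded contact homology. For a contact form $\lambda$ on a closed three-manifold, let $\vol(\lambda)=\int|\lambda\wedge d\lambda|$.

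\begin{theorem}[{\cite{Hut11, CHR15}; see \cite[Section 2]{Iri15}}]\label{thm:ech}
Let $\lambda_*$ be a contact form on a closed connected three-manifold. There are numbers $N_k>0$ and positive functions $c_k$, $k\geq1$, on the set of forms $\lambda=e^\varphi\lambda_*$ with $\varphi$ smooth, such that:
\begin{itemize}
\item[(i)] $c_k(\lambda)$ is a finite sum of periods of closed Reeb orbits of $\lambda$, with repetitions allowed;
\item[(ii)] $c_k(a\lambda)=a\,c_k(\lambda)$ for constants $a>0$, and $c_k(e^\varphi\lambda)\geq c_k(\lambda)$ if $\varphi\geq0$;
\item[(iii)] $c_k(\lambda)^2/N_k\to\vol(\lambda)$ as $k\to\infty$.
\end{itemize}
\end{theorem}

\noindent It follows from (ii) that
\begin{equation}\label{lip}
|\log c_k(e^\varphi\lambda)-\log c_k(\lambda)|\leq\|\varphi\|_\infty.
\end{equation}

Next, let $(D,g)$ be an oriented Riemannian surface, not necessarily complete, with curvature $K$. Denote by $SD$ its unit tangent bundle, by $\alpha$ the canonical contact form, by $X$ the geodesic vector field and by $\phi_s$ its local flow. If $g=e^{2b}(dx_1^2+dx_2^2)$ and $\theta$ is the angle with the first axis, then
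\begin{equation}\label{X}
X=e^{-b}\big(\cos\theta\,\partial_1+\sin\theta\,\partial_2+(\cos\theta\,\partial_2b-\sin\theta\,\partial_1b)\,\partial_\theta\big).
\end{equation}
Hence $X=X_++X_-$, where the complex vector fields $X_\pm$ change the Fourier degree in $\theta$ by $\pm1$. The fields $X$, $\partial_\theta$ and $[X,\partial_\theta]$ form a global frame, and $[X,[X,\partial_\theta]]=-K\partial_\theta$; see \cite{GuK80}. Therefore, if $\zeta\in T_z^*SD\setminus\{0\}$ and $\zeta(X)=0$, then
\begin{equation}\label{jac}
j_\zeta(s):=\zeta\big(d\phi_{-s}(\partial_\theta|_{\phi_sz})\big)
\quad\mbox{is a nonzero solution of}\quad j''+Kj=0.
\end{equation}

We use the following properties of the wave front set of a distribution $f$; see \cite[Chapter VIII]{Hor90}. The set $\WF(f)$ projects onto the singular support of $f$, and diffeomorphisms act on it by their cotangent lifts. One has $\WF(\bar f)=-\WF(f)$. If $Xf=0$, then $\zeta(X)=0$ for all $\zeta\in\WF(f)$.

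Finally, every real-analytic set is a countable union of analytic submanifolds \cite{BiM88}. A closed smooth manifold has a real-analytic structure, and smooth functions and tensors on it can be approximated in $C^\infty$ by analytic ones \cite{Gra58}.

\section{Preliminaries}

To treat potentials and metrics together, we study the zero energy level of $H_V$ for $V=\Phi(u)$, where
\begin{equation}\label{Phi}
\Phi(r)=r-E\qquad\mbox{or}\qquad\Phi(r)=-\tfrac12e^{2r}.
\end{equation}
In both cases, $\Phi'$ never vanishes. Suppose that $0$ is a regular value of $V$, and set
\[
Y=\{H_V=0\},\qquad D=\{V<0\},\qquad g=2|V|\,g_0\ \mbox{ on }D.
\]
We disregard the trivial case $D=\emptyset$. The projection to $M$ is denoted by $\pi$, and the time of the Hamiltonian flow by $\tau$. By the Jacobi--Maupertuis principle, $Y\setminus\{p=0\}$ is identified with the unit tangent bundle $SD$ of $g$, and the Hamiltonian flow becomes the geodesic flow after the time change $ds=2|V|\,d\tau=p\,dx$. For the second choice in \eqref{Phi}, $D=M$ and $g=g_u$.

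\begin{lemma}\label{lem:contact}
For small $\epsilon>0$, the form $\lambda=p\,dx-\epsilon\,d\langle p,\nabla V\rangle$ is a contact form on $Y$. Its Reeb orbits are the Hamiltonian orbits, and the Reeb period of a closed orbit is its action $\oint p\,dx$. Moreover,
\begin{equation}\label{vol}
\vol(\lambda)=4\pi\int_D|V|\,dA.
\end{equation}
An orbit that avoids $\{p=0\}$ is a complete geodesic of $g$.
\end{lemma}

\begin{proof}
The value of $\lambda$ on the Hamiltonian vector field is
\[
|p|^2-\epsilon\nabla^2V(p,p)+\epsilon|\nabla V|^2,
\]
which has a positive lower bound on $Y$ for small $\epsilon$. Since $d\lambda=dp\wedge dx$, the first assertions follow. Stokes' theorem on $\{H_V\leq0\}$, whose fibres are discs of area $2\pi|V|$, gives \eqref{vol}. Along an orbit, $\int ds$ differs from $\int\lambda$ by a bounded quantity, so it diverges in both time directions.
\end{proof}

The next lemma is a variant of the Liouville--Arnold theorem in which the level sets are not assumed to be compact.

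\begin{lemma}\label{lem:integral}
Assume that $M$ is oriented. Let $U\subset SD$ be an open union of complete geodesics. Suppose that $I\in C^\infty(U,\R)$ satisfies $XI=0$ and that $\partial_\theta I$ never vanishes. Then periodic points are dense in $U$.
\end{lemma}

\begin{proof}
Define a vector field $Z$ on $U$ by $\alpha(Z)=0$ and $i_Zd\alpha=dI$, and let $\psi_r$ be its local flow. The field $Z$ is tangent to the level surfaces of $I$, is linearly independent of $X$, and is preserved by $\phi_s$. The Liouville measure of $U$ is finite, so recurrent points are dense in $U$. It suffices to approximate a recurrent point $z$ by periodic points.

The map $(s,r)\mapsto\phi_s\psi_rz$ gives coordinates near $z$ on its level surface. By recurrence,
\begin{equation}\label{ret}
\phi_{s_n}z=\psi_{r_n}z\qquad\mbox{for some }s_n\to\infty\mbox{ and }r_n\to0.
\end{equation}
If $r_n=0$ for arbitrarily large $n$, then $z$ is periodic. We may therefore assume that $r_n\neq0$ for all $n$.

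Let $J$ be the maximal interval of existence of $r\mapsto\psi_rz$. Since $\phi_{s_n}$ is a diffeomorphism of $U$ preserving $Z$, \eqref{ret} gives $J=J-r_n$. Hence $J=\R$, and the two flows define an action of $\R^2$ on the orbit $\Sigma$ of $z$. The stabilizer is discrete and contains the vectors $(s_n,-r_n)$. These do not lie on one line, because $0\neq r_n/s_n\to0$. Thus $\Sigma$ is a compact torus, and it is a component of a level surface of $I$.

Since $\partial_\theta I\neq0$, the map $\pi:\Sigma\to D$ is a local diffeomorphism, and we pull $g$ back to $\Sigma$. For $c$ near $I(z)$, move each point of $\Sigma$ slightly along its fibre until $I=c$. This gives an invariant torus $\Sigma_c$, which we regard as the graph of a unit vector field $v_c$ on $\Sigma$. If $c\neq c'$, then $v_c\neq v_{c'}$ at every point. The one-form $\beta_c$ dual to $v_c$ is closed, because $d\alpha$ vanishes on invariant surfaces.

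As $X$ and $Z$ commute, the flow on $\Sigma_c$ is conjugate to a linear flow. Its rotation vector $\rho_c\in H_1(\Sigma,\R)$ depends continuously on $c$. Averaging along orbits,
\[
\langle\beta_c,\rho_c\rangle=1,\qquad\langle\beta_{c'},\rho_c\rangle<1\quad\mbox{for }c'\neq c.
\]
If $\rho_{c'}=a\rho_c$ with $a>0$ and $c'\neq c$, these relations give both $a<1$ and $1/a<1$. The direction of $\rho_c$ is therefore a continuous injective function of $c$, and it is rational for a dense set of $c$. The corresponding tori consist of periodic points and accumulate on $\Sigma$.
\end{proof}

\section{Derivatives of the spectral invariants}

Let $(V_t)_{t\in J}$ be a smooth family of potentials, where $J$ is an open interval, and suppose that $0$ is a regular value of each $V_t$. Write $\dot V_t=\partial_tV_t$. Let $B$ be the set of $t\in J$ such that
\begin{equation}\label{bad}
\int_{D_t}\dot V_t\,dA>0\qquad\mbox{and}\qquad
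\oint_\gamma\dot V_t\,d\tau<0\quad\mbox{for every periodic orbit }\gamma\subset Y_t.
\end{equation}
For each $m$, the existence of an orbit with period in $[1/m,m]$ and $\oint\dot V_t\,d\tau\geq0$ is a closed condition. Hence $B$ is a Borel set.

\begin{prop}\label{prop:line}
The set $B$ has Lebesgue measure zero.
\end{prop}

The assertion is local in $t$, so we may shrink $J$ and use a single $\epsilon$ in Lemma \ref{lem:contact}. Follow one component of $Y_t$. By Gray's stability theorem, the contact forms on it pull back to forms $e^{\varphi_t}\lambda_*$ on a fixed manifold, with $\varphi_t$ smooth in $t$. Set $c_k(t)=c_k(e^{\varphi_t}\lambda_*)$. By \eqref{lip}, we may assume that the functions $\log c_k$ have a common Lipschitz constant on $J$.

\begin{lemma}\label{lem:mono}
For each $k$ and each $t_0\in B$, the function $c_k$ is nondecreasing on a neighbourhood of $t_0$.
\end{lemma}

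\begin{proof}
Fix $\Lambda>c_k(t_0)$. There are an interval $J'$ around $t_0$ and a $C^\infty$ neighbourhood of the data $(g_0,(V_t))$ such that, for all data in this neighbourhood and all $t\in J'$,
\begin{equation}\label{strict}
\oint_\gamma\dot V_t\,d\tau<0\quad\mbox{for every periodic orbit }\gamma\subset Y_t\mbox{ of action at most }\Lambda.
\end{equation}
Indeed, the periods of such orbits are uniformly bounded above, by the proof of Lemma \ref{lem:contact}. They are bounded away from zero because the vector field does not vanish. A sequence of counterexamples would thus have a limit contradicting \eqref{bad} at $t_0$.

By Gray's theorem, nearby data give forms $e^{\tilde\varphi_t}\lambda_*$ with $\tilde\varphi_t$ uniformly close to $\varphi_t$. By \eqref{lip}, the corresponding functions $c_k$ are uniformly close, and we may assume that they are smaller than $\Lambda$ on $J'$. A limit of nondecreasing functions is nondecreasing. It is therefore enough to prove monotonicity on $J'$ for data that satisfy \eqref{strict} and are real-analytic in $(t,x)$.

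For such data, consider the triples $(t,z,T)$ such that $z\in Y_t$ is periodic with period $T>0$. They form a real-analytic set, hence a countable union of submanifolds. On each submanifold, the action $\mathscr A=\oint p\,dx$ satisfies
\begin{equation}\label{dA}
d\mathscr A=-\Big(\oint\dot V_t\,d\tau\Big)\,dt.
\end{equation}
Indeed, a variation $\delta\gamma$ of the orbit changes its action by $\oint dH_{V_t}(\delta\gamma)\,d\tau$, and the energy constraint gives $dH_{V_t}(\delta\gamma)=-\dot V_t\,\delta t$.

By Sard's theorem, almost every $t$ is a regular value of the first coordinate on all these submanifolds. Near a regular point, \eqref{dA} shows that $\mathscr A$ is a smooth function of $t$ alone. We obtain countably many smooth functions $a_i$, defined on intervals, such that for almost every $t$, every action is one of the numbers $a_i(t)$. By \eqref{strict} and \eqref{dA}, $a_i'>0$ wherever $a_i\leq\Lambda$.

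By Theorem \ref{thm:ech}(i), for almost every $t$, $c_k(t)=b(t)$ for one of the countably many finite sums $b$ of the $a_i$. Almost everywhere on $\{c_k=b\}$, we have $c_k'=b'>0$. Since $c_k$ is Lipschitz, it is nondecreasing on $J'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:line}]
Let $\nu(t)$ be the contact volume of the chosen component. By Theorem \ref{thm:ech}(iii), $\log c_k-\frac12\log N_k$ converges pointwise to $\frac12\log\nu$. These functions are uniformly Lipschitz, so their derivatives converge in the weak-$*$ topology of $L^\infty(J)$. By Lemma \ref{lem:mono}, for every bounded Borel set $B'\subset B$,
\[
\frac12\int_{B'}(\log\nu)'\,dt=\lim_{k\to\infty}\int_{B'}(\log c_k)'\,dt\geq0.
\]
Thus $\nu'\geq0$ almost everywhere on $B$. Summing over the components and using \eqref{vol}, we get $\int_{D_t}\dot V_t\,dA\leq0$ for almost every $t\in B$. By \eqref{bad}, $B$ has measure zero.
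\end{proof}

Denote by $\mathscr P(V)$ the weakly closed convex hull of the invariant probability measures on periodic orbits in $Y$. It is compact and invariant under the time reversal $R(x,p)=(x,-p)$.

\begin{prop}\label{prop:proj}
Assume {\rm (H)} and let $V=\Phi(u)$. With probability one, if $0$ is a regular value of $V$ and $D\neq\emptyset$, then there is an $R$-invariant $\mu\in\mathscr P(V)$ such that $\pi_*\mu$ is the normalized restriction of $dA$ to $D$.
\end{prop}

\begin{proof}
Let $\mathscr Q$ be the countable set of finite rational combinations of the $h_j$. For $h\in\mathscr Q$, let $\mathscr B_h$ be the set of $u\in C^\infty(M)$ for which $0$ is a regular value of $\Phi(u)$ and \eqref{bad} holds with $\Phi'(u)h$ in place of $\dot V_t$. As before, this is a Borel set. By Proposition \ref{prop:line}, applied to $V_t=\Phi(u+th)$, it meets every line with direction $h$ in a null set.

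Write $h=\sum_{j\leq n}q_jh_j$. Conditionally on $(\xi_j)_{j>n}$, the vector $(\xi_1,\ldots,\xi_n)$ has a density. Fubini's theorem gives $\mathrm P\{u\in\mathscr B_h\}=0$. Hence, a.s., $u$ belongs to none of the $\mathscr B_h$.

Suppose that the normalized area of $D$ is not in $\pi_*\mathscr P(V)$. By the Hahn--Banach theorem, after subtracting a constant, there is $F\in C(M)$ with
\[
\int_DF\,dA>0,\qquad\sup_{\mu\in\mathscr P(V)}\int F\circ\pi\,d\mu<0.
\]
These inequalities persist under small uniform changes of $F$, and $\Phi'(u)\mathscr Q$ is dense in $C(M)$. So $u\in\mathscr B_h$ for some $h$, an event of probability zero. We conclude that a.s.\ some $\mu\in\mathscr P(V)$ has the required projection, and we replace it by $\frac12(\mu+R_*\mu)$.
\end{proof}

\section{Invariant measures with uniform projection}\label{sec:measure}

In this section, $V$ is a deterministic smooth potential with regular value $0$. We fix a probability measure $\mu$ on $Y$, invariant under the flow and under $R$, whose projection is the normalized restriction of $dA$ to $D$.

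\begin{prop}\label{prop:support}
Periodic points are dense in $Y\setminus\supp\mu$.
\end{prop}

Passing to the orientation cover if necessary, we assume that $M$ is oriented. The set $\{p=0\}\cap Y$ projects to $\partial D$, so it is $\mu$-null. After the time change, $2|V|\mu$ is an $X$-invariant measure on $SD$. A constant multiple of it has the form $\mu_x(d\theta)\,dA_g(x)$, where the $\mu_x$ are probability measures on the fibres.

We identify this measure with a distribution $w$ by means of the Liouville measure $dA_g\,d\theta/2\pi$. Then $Xw=0$ and
\[
w=\sum_{k\in\mathbb Z}w_k,\qquad w_k(x,\theta)=\int e^{ik(\theta-\theta')}\mu_x(d\theta').
\]
We have $|w_k|\leq1$ and $w_0=1$. By $R$-invariance, $w_k=0$ for odd $k$. Define the distribution
\begin{equation}\label{f}
f=1+2\sum_{k>0}w_k=\lim_{r\uparrow1}\int\frac{1+re^{i(\theta-\theta')}}{1-re^{i(\theta-\theta')}}\,\mu_x(d\theta').
\end{equation}
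Its real part is $w$, and its imaginary part is the fibrewise Hilbert transform of $w$.

\begin{lemma}\label{lem:f}
\begin{itemize}
\item[(a)] $Xf=0$.
\item[(b)] Every $\zeta\in\WF(f)$ satisfies $\zeta(\partial_\theta)\geq0$.
\end{itemize}
\end{lemma}

\begin{proof}
The component of degree $k$ in $Xw=0$ reads
\begin{equation}\label{rec}
X_+w_{k-1}+X_-w_{k+1}=0.
\end{equation}
Hence the components of $Xf$ of degree $k\geq2$ vanish. Since $w_0$ is constant, $X_\pm w_0=0$, and \eqref{rec} with $k=1$ gives $X_-w_2=0$. The components of $Xf$ of degrees $1$, $0$ and $-1$ are $X_+w_0+2X_-w_2$, $2X_-w_1$ and $X_-w_0$. They all vanish, and there are none of lower degree. This proves (a).

For (b), take smooth cutoffs $\chi_1(x)$ and $\chi_2(\theta)$ in a chart. Let $(\eta,\sigma)$ be the variables dual to $(x,\theta)$. Since $|w_k|\leq1$, for $\sigma<0$ and every $N$,
\[
|\widehat{\chi_1\chi_2f}(\eta,\sigma)|\leq C\sum_{k\geq0}|\hat\chi_2(\sigma-k)|\leq C_N(1+|\sigma|)^{-N}.
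\]
This is rapid decay in each cone $\{\sigma<-c|\eta|\}$ with $c>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:support}]
The set $U=Y\setminus\supp\mu$ is open and invariant. Every neighbourhood in $Y$ of a point $(x,0)$ contains all points of $Y$ above a small disc centred at $x$. That disc meets $D$ in a set of positive area, so $(x,0)\in\supp\mu$. Thus $U\subset SD$, and by Lemma \ref{lem:contact}, $U$ is a union of complete geodesics.

On $U$ we have $w=0$, so $f=iI$ for a real distribution $I$. By Lemma \ref{lem:f}(a), $I$ is invariant under $\phi_s$. Since $I$ is real, $\WF(I)=-\WF(I)$, and Lemma \ref{lem:f}(b) forces $\zeta(\partial_\theta)=0$ on $\WF(I)$. This set is invariant under the lifted flow, so each $\zeta\in\WF(I)$ satisfies $j_\zeta\equiv0$. As $\zeta(X)=0$, this contradicts \eqref{jac}. Therefore $\WF(I)$ is empty and $I$ is smooth.

Consider a coordinate box in $U$ that is the product of a disc and an arc. For almost every $x$ in the disc, $\mu_x$ gives no mass to the arc. Letting $r\uparrow1$ in \eqref{f}, we find that, almost everywhere in the box,
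\[
I(x,\theta)=\int\cot\frac{\theta-\theta'}2\,\mu_x(d\theta'),\qquad
\partial_\theta I(x,\theta)=-\int\frac{\mu_x(d\theta')}{2\sin^2\frac{\theta-\theta'}2}\leq-\frac12.
\]
By continuity, $\partial_\theta I\leq-\frac12$ throughout $U$. Lemma \ref{lem:integral} completes the proof.
\end{proof}

\section{Persistence of the periodic orbits}

Theorems \ref{thm:gen} and \ref{thm:equi} require an almost sure form of the transversality argument behind the bumpy metric theorem \cite{Ano82}. Let $V=\Phi(u)$ have regular value $0$. There are two kinds of periodic orbits in $Y$.

An orbit that avoids $\{p=0\}$ is a closed geodesic of $g$. We call it \emph{regular} if its linearized return map, over the minimal period, does not have the eigenvalue $1$.

An orbit that meets $\{p=0\}$ is a \emph{brake orbit}. It consists of a segment joining two consecutive points of the curve $Y\cap\{p=0\}$, followed by the reverse segment. Take a disc transverse to the flow at an interior point of the segment. Flowing this curve forwards from the initial point, and backwards from the final point, we get two arcs in the disc. We call the orbit \emph{regular} if these arcs cross transversally there.

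By the implicit function theorem, a regular orbit of either kind persists under $C^\infty$-small changes of $u$.

\begin{lemma}\label{lem:regular}
Assume {\rm (H)}. With probability one, if $0$ is a regular value of $\Phi(u)$, then all periodic orbits in $Y$ are regular.
\end{lemma}

\begin{proof}
Fix a deterministic $u_*$ such that $0$ is a regular value of $\Phi(u_*)$. Let $\gamma$ be a closed geodesic traversed once, or the segment of a brake orbit. We take a transverse disc in the bundle of oriented directions, so that it serves for all nearby $u$.

Nearby orbits of the same kind are the zeros of a map $\Psi(u,z)\in\R^2$, where $z$ ranges over an open subset of $\R^2$. In the first case, $\Psi$ is the return map minus the identity. In the second, $z$ consists of a parameter on each arc, and $\Psi$ is the difference of the two points. Regularity means that $D_z\Psi$ is invertible.

We claim that $D_u\Psi$ is onto at the zero corresponding to $\gamma$. At a double point of $\pi(\gamma)$, the two velocities have equal length. They are not equal, by minimality of the period. They are not opposite, since reversibility would give a point with $p=0$ halfway between them. Hence double points are transverse, and there are at most countably many. We can thus choose a small disc in $D$ that is crossed only once by $\pi(\gamma)$.

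A variation $h$ of $u$ supported in this disc changes $g$ by $2\tilde hg$, where $\tilde h=\Phi'(u_*)h/(2\Phi(u_*))$. The normal displacement $y$ of the geodesic then solves
\[
y''+Ky=\partial_n\tilde h,
\]
where $n$ is the unit normal. The right-hand side can be any smooth function supported in a short interval. By variation of constants, the resulting change of $(y,y')$ across this interval can be any vector of $\R^2$. This proves the claim.

The linear map $D_u\Psi$ is continuous for the $C^1$ norm. By (H), it is onto already on the span of some $h_1,\ldots,h_m$, and this remains true for $(u,z)$ in a neighbourhood. Apply the parametric form of Sard's theorem on each translate of this span. For almost every $(\xi_1,\ldots,\xi_m)$, all zeros in that neighbourhood are regular. Conditioning on $(\xi_j)_{j>m}$, we see that the probability of a nonregular zero there is zero.

Finally, the triples consisting of $u_*$, an initial point of $\gamma$ and its duration form a second countable space. Countably many of the above neighbourhoods therefore account for all orbits.
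\end{proof}

\section{Density of the periodic orbits}\label{sec:density}

\begin{proof}[Proof of Theorem \ref{thm:as}]
Let $\mu$ be given by Proposition \ref{prop:proj}. Since $\mu\in\mathscr P(V)$, its support lies in the closure of the set of periodic points. By Proposition \ref{prop:support}, so does the rest of $Y$. The two choices in \eqref{Phi} give the second assertion of (a), and (b).

By the theorems of Sard and Fubini, almost every $E\in\R$ is a.s.\ a regular value of $u$. Choose a countable dense set $\mathscr E$ of such numbers. The image under $H_u$ of any nonempty open set contains an interval, so the union of the levels $\{H_u=E\}$, $E\in\mathscr E$, is dense in $T^*M$. This gives the first assertion of (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Let $(O_i)$ be a countable base of nonempty open sets of $T^*M$. Let $\mathscr O_i$ be the interior, in $C^\infty(M)$, of the set of $u$ for which $H_u$ has a periodic point in $O_i$. Define $\mathscr O_i'$ in the same way for the closed geodesics of $g_u$, using a base of the bundle of oriented directions. Set
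\[
\mathscr G=\bigcap_i(\mathscr O_i\cap\mathscr O_i').
\]
Every $u\in\mathscr G$ has the two required properties. Apply Theorem \ref{thm:as} and Lemma \ref{lem:regular} to $g_u$ and to the energies in $\mathscr E$. They show that $\mathrm P\{u\in\mathscr G\}=1$ for every field satisfying (H).

Let $\mathscr X$ be admissible. Then $\mathscr G\cap\mathscr X$ is a $G_\delta$ subset of $\mathscr X$. Choose functions $h_j$ with dense span in $\mathscr X$, and rescale them so that $\sum_j\|h_j\|<\infty$ for every continuous seminorm. Let the $\xi_j$ be independent and uniform on $[-a,a]$. Then (H) holds for every $u_0\in\mathscr X$, and the law of $\sum\xi_jh_j$ has compact support in $\mathscr X$. This proves prevalence. Letting $a\downarrow0$, we see that every $u_0$ lies in the closure of $\mathscr G\cap\mathscr X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Embed $M$ analytically in some $\R^m$ and apply Theorem \ref{thm:gen} to the restrictions of entire functions. We obtain $u_n\to0$ in this space, and vectors $v_n\to v$ tangent to closed geodesics of $g_{u_n}$.

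Since $v\neq0$, there are four analytic vector fields on $M$ whose lifts to $TM$ span $T_v(TM)$. Compose their flows and use the inverse function theorem. For large $n$, this gives analytic diffeomorphisms $\Theta_n$ with $d\Theta_n(v)=v_n$, and the four flow times tend to zero. Hence $\Theta_n$ tends to the identity uniformly on a fixed complex neighbourhood of $M$. The metrics $g^{(n)}=\Theta_n^*g_{u_n}$ have the required properties on a smaller neighbourhood.
\end{proof}

\section{Equidistribution of the closed geodesics}\label{sec:equi}

\begin{proof}[Proof of Theorem \ref{thm:equi}]
Fix $u$ for which the conclusions of Theorem \ref{thm:as}(b), Proposition \ref{prop:proj} and Lemma \ref{lem:regular} hold, with the second choice in \eqref{Phi}. Suppose that $g_u$ has conjugate points. Define $f$ by \eqref{f}, on the orientation cover if $M$ is not orientable. The measure represented by $w=\operatorname{Re}f$ is a weak limit of positive combinations of arclength measures on closed geodesics. It suffices to prove that $f=1$.

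Let $z$ be tangent to a geodesic with conjugate points, and suppose that $\zeta\in\WF(f)$ lies above $z$. By Lemma \ref{lem:f} and invariance, $j_\zeta\geq0$ on $\R$. But by Sturm's separation theorem, every nonzero solution of the Jacobi equation along this geodesic changes sign. This contradicts \eqref{jac}. Hence the largest open set $\Omega$ on which $f$ is smooth is nonempty. It is invariant.

Reversing the orientation replaces $f$ by $\bar f$. Thus $\operatorname{Re}f$ and $(\operatorname{Im}f)^2$ descend to smooth first integrals on an open invariant subset of $SM$. At a periodic point, the differential of a first integral is fixed by the transpose of the linearized return map, so it vanishes if the orbit is regular. Regular periodic orbits are dense. Therefore both functions, and hence $f$, are locally constant on $\Omega$.

We now make an observation. Suppose that $f$ equals a constant $c$ on the product of a disc $B$ and an arc. For almost every $x\in B$, the distribution $f(x,\cdot)-c$ on the circle has no negative Fourier modes and vanishes on the arc. It is the boundary value of a holomorphic function in the unit disc, so it vanishes identically by the reflection principle. Hence $c=1$, and $f=1$ on the whole bundle above $B$.

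By this observation, $f=1$ above some disc $B$. Any point $x$ is joined to $B$ by a geodesic, so by invariance, $f=1$ near some vector above $x$. By the observation again, $f=1$ above a neighbourhood of $x$. Thus $f=1$ everywhere.

Finally, every metric on the sphere or the projective plane has conjugate points. A metric without conjugate points on the torus or the Klein bottle is flat, by Hopf's theorem \cite{Hop48}. It then has nonregular closed geodesics, which Lemma \ref{lem:regular} excludes.
\end{proof}

\begin{remark}
When $\chi(M)<0$ and $g_u$ has no conjugate points, we have proved density in the unit tangent bundle and equidistribution in $M$, but not equidistribution in the unit tangent bundle. For $C^\infty$-generic metrics, the latter is part of \cite{LiL26}.
\end{remark}

\end{document}
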